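\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{bbm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bk}{\mathbbm{k}}
\newcommand{\gC}{\mathbf{C}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\oM}{\overline{M}}
\newcommand{\Com}{\mathbf{Com}}
\newcommand{\Sym}{\mathrm{Sym}}
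\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\lra}{\longrightarrow}

\title{Configuration spaces and divided powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The 1-point compactifications of the unordered configuration spaces of a manifold form a commutative monoid, for which Randal-Williams has given a derived presentation. We show that at every prime this reduces to a presentation by free divided power algebras, whose only input is the cup product. This extends Knudsen's rational formula to $\bF_p$ and $\bZ_{(p)}$ coefficients, for all primes and in all dimensions. In particular, the integral homology of the configuration spaces is determined by the chain homotopy class of the cup product. As an example we calculate the integral homology of all unordered configuration spaces of the torus.
\end{abstract}

\maketitle

\section{Introduction}

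Throughout, $\oM$ is a connected compact manifold of dimension $d \geq 1$, possibly with boundary, and $M$ is its interior. Write $C_n(M)$ for the space of $n$-element subsets of $M$, and $(-)^+$ for 1-point compactification. Taking unions of configurations makes $\gC(M) : n \mapsto C_n(M)^+$ a commutative monoid in $\bN$-graded pointed spaces, and Randal-Williams \cite[Theorem 1.1]{RW} has shown that
\begin{equation}\label{eq:RW}
\gC(M) \simeq \Com(M^+[1]) \otimes^\bL_{\Com(M^+[2])} S^0[0].
\end{equation}
Here $\Com$ is the free commutative monoid, $[n]$ places an object in grading $n$ (which we call \emph{weight}), and the module structure comes from the diagonal. Rationally this leads to Knudsen's formula \cite{Knudsen}. At a prime the homology of a free commutative monoid is much larger than a symmetric algebra, and on the face of it \eqref{eq:RW} gives only a spectral sequence. We will evaluate it at every prime.

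Fix a prime $p$ and put $\bk = \bZ_{(p)}$. Call a non-negatively graded chain complex $U$ of $\bk$-modules \emph{minimal} if it is free of finite rank in each weight and its differential is divisible by $p$. Let $\Gamma(U)$ be the subalgebra of the free graded-commutative algebra on $U \otimes \bQ$ generated by $U$ and by the $\gamma_j(x) = x^j/j!$ for $x \in U$ of positive even degree. It is a differential graded algebra (dga): polynomial on the generators of degree zero, exterior on those of odd degree, and a divided power algebra on the rest.

A \emph{Moore complex} is a shift of $\bk \overset{p}\to \bk$. We need two sums of these, which depend only on the ranks of $U$.
\begin{enumerate}[(i)]
\item For each basis element of $U$ of positive even degree $m$ and weight $n$, and each $i \geq 1$, the complex $D(U)$ has a Moore complex in degrees $(p^im+2, p^im+1)$ and weight $p^in$.
\item Put $E_0 = 0$ and $E_{m+1} = \Sigma E_m \oplus D(\Sigma^m\bk[1] \oplus E_m)$, so that $E_1=E_2=0$. For each basis element of $U$ of degree $m$ and weight $n$, the complex $E(U)$ has a copy of $E_m$ with its weights multiplied by $n$.
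\end{enumerate}
For minimal complexes $V$ and $V'$, abbreviate
\[E(V,V') := E(V[1]) \oplus \Sigma E(V'[2]) \oplus D(E(V'[2])).\]

Now let $V$ be a minimal complex equivalent to $C_*(\oM, \partial\oM;\bk)$. Let $\delta : V \to V \otimes V \to \Gamma(V)$ be any chain map representing the diagonal, followed by multiplication. It extends to a map of dga's $\Gamma(V[2]) \to \Gamma(V[1])$.

\begin{thm}\label{thm:NoLabels}
For every prime $p$ there is an equivalence of weight-graded commutative dga's
\[\widetilde{C}_*(\gC(M);\bk) \simeq \Big(\Gamma(V[1]) \otimes^\bL_{\Gamma(V[2])} \bk\Big) \otimes \Gamma(E(V,V)).\]
\end{thm}

So the free commutative monoids in \eqref{eq:RW} may be replaced by free divided power algebras, at the cost of a tensor factor which depends only on the mod $p$ Betti numbers of $M$.

To treat non-orientable or odd-dimensional manifolds we need labels. Let $L \to M$ be a vector bundle of rank $r$ with orientation local system $\cO$, and let $C_n(M;L)$ be the space of configurations in $M$ with each point labelled by a vector in its fibre. Choose minimal complexes
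\[V \simeq C_*(\oM, \partial\oM; \cO \otimes \bk), \qquad V' \simeq C_*(\oM, \partial\oM; \bk).\]
As $\cO \otimes \cO = \bZ$, the diagonal again gives $\delta : V' \to V \otimes V \to \Gamma(V)$.

\begin{thm}\label{thm:Main}
For every prime $p$, if $r$ is even there is an equivalence of weight-graded chain complexes
\[\bigoplus_{n} \Sigma^{-rn}\widetilde{C}_*(C_n(M;L)^+;\bk)[n] \simeq \Big(\Gamma(V[1]) \otimes^\bL_{\Gamma(V'[2])} \bk\Big) \otimes \Gamma(E(V,V')),\]
and if $r$ is odd there is an equivalence
\[\bigoplus_{n} \Sigma^{-(r-1)n}\widetilde{C}_*(C_n(M;L)^+;\bk)[n] \simeq \Gamma\big(\Sigma V[1] \oplus E(\Sigma V[1])\big).\]
\end{thm}

The substance is in the even case. Poincar\'e duality turns it into the following.

\begin{cor}\label{cor:Main}
Let $d$ be even and $\cO$ be the orientation system of $M$. Put $H = V/p = H_*(\oM,\partial\oM;\cO \otimes \bF_p)$ and $H' = V'/p = H_*(\oM,\partial\oM;\bF_p)$, and write $\Gamma(H) = \Gamma(V)/p$ and $\Gamma(H') = \Gamma(V')/p$. Then $H^i(C_n(M);\bF_p)$ is isomorphic to the part of weight $n$ and total degree $dn-i$ of
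\[\Tor^{\Gamma(H'[2])}_*\big(\Gamma(H[1]), \bF_p\big) \otimes \Gamma(E(V,V'))/p.\]
The module structure is given by the dual of the cup product
\[H^*_c(M;\cO \otimes \bF_p)^{\otimes 2} \lra H^*_c(M;\bF_p).\]
\end{cor}

In Section \ref{sec:Applications} we write down a small complex for these Tor groups, and for their integral analogue. We deduce that if $M$ is orientable with torsion-free homology then the groups $H_*(C_n(M);\bZ)$ depend only on the ring $H^*_c(M;\bZ)$. We also determine $H_*(C_n(S^1 \times S^1);\bZ)$ for all $n$.

\vspace{2ex}

\noindent\textbf{Context.} The homology of $C_n(M)$ over a field was calculated by Cohen \cite{CLM} for $M = \bR^d$, by B\"odigheimer--Cohen--Taylor \cite{BCT} when $d$ is odd or the field is $\bF_2$, and rationally by F\'elix--Thomas \cite{FT} and Knudsen \cite{Knudsen}. For even $d$ and odd $p$ we know of no earlier formula of this kind valid for all $M$. The closest result is that of Bianchi--Stavrou \cite[Theorem B]{BS}, who express the homology for an orientable surface with one boundary component by Ext groups over a divided power algebra. Zhang \cite{Zhang} and Chen--Zhang \cite{CZ} treat small numbers of points using spectral Lie algebras. Petersen \cite{Petersen} gives a chain model whose input is the whole $E_\infty$-algebra of compactly supported cochains, and Idrissi--Roca i Lucio \cite{IRmodel} give point-set chain models for parallelisable manifolds. Idrissi--Roca i Lucio \cite{IRtorus} also found the first odd torsion for the torus, with $2p$ points.

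Our starting point, Lemma \ref{lem:presentation}, is a linear form of \eqref{eq:RW}, which itself builds on ideas of Banerjee \cite{Banerjee} and is related to \cite{BCM, Kallel}. The labelled version \cite[Theorem 1.2]{RW} holds in general only rationally, by the corrigendum of Moore and Randal-Williams \cite{MRW}. We do not use it, and Theorem \ref{thm:Main} serves as a substitute at each prime. Lemmas \ref{lem:dp}--\ref{lem:Cartan} are a form of Cartan's calculation of the homology of Eilenberg--Mac Lane spaces \cite{Cartan}, read through symmetric powers as in \cite{Dold, Milgram}. Lemma \ref{lem:vanishing} is a Cartan formula for homotopy operations of the kind studied by Bousfield and Dwyer (see \cite{Dwyer} for $p=2$). We include proofs of these. The new step is to combine them to split the presentation.

\section{Applications}\label{sec:Applications}

\subsection{Homology of configuration spaces}
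Following \cite[Section 2.1]{RW}, let $W$ be the sum of the orientation line bundle of $M$ and a trivial bundle of rank $d-1$. Then $C_n(M;W)$ is an orientable $2dn$-manifold homotopy equivalent to $C_n(M)$, so
\[H^i(C_n(M);R) \cong \widetilde{H}_{2dn-i}(C_n(M;W)^+;R)\]
for any $\bk$-algebra $R$. Apply Theorem \ref{thm:Main} to $L=W$ and tensor with $R$. We find $H^i(C_n(M);R)$ as the homology of the right-hand side in weight $n$, in degree $dn-i$ if $d$ is even and in degree $(d+1)n-i$ if $d$ is odd. For $R=\bF_p$ the differentials of $\Gamma(V)$, $\Gamma(V')$ and $\Gamma(E(V,V'))$ vanish, and Corollary \ref{cor:Main} follows.

For the rest of this section $d$ is even and $L=W$.

\subsection{Knudsen's formula at a prime}\label{sec:Tate}
Take $R = \bF_p$, or take $R=\bk$ if $V$ and $V'$ have zero differential. Choose a homogeneous basis of $V'$. For a basis element $z$ of positive even degree, put $c_i = \gamma_{p^i}(z)$. Then
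\begin{equation}\label{eq:lambda}
c_{i-1}^p = p\lambda_i c_i, \qquad \text{where } \lambda_i = \frac{(p^i)!}{p\,((p^{i-1})!)^p} \in \bk^\times.
\end{equation}
Following Tate \cite{Tate}, resolve $R$ over $\Gamma(z) \otimes R$ by adjoining exterior variables $s_i$ ($i \geq 0$) and divided power variables $\varphi_i$ ($i \geq 1$), with $\partial s_i = c_i$ and $\partial\varphi_i = c_{i-1}^{p-1}s_{i-1} - p\lambda_i s_i$. This is a resolution because it has finite rank in each weight, and modulo $p$ it is the tensor product of the periodic resolutions over the rings $\bF_p[c_i]/(c_i^p)$. For the other basis elements use the Koszul resolution.

Thus $\big(\Gamma(V[1]) \otimes^\bL_{\Gamma(V'[2])} \bk\big) \otimes R$ is calculated by the complex
\begin{equation}\label{eq:Tate}
R \otimes \Gamma\big(V[1] \oplus \Sigma V'[2]\big) \otimes \bigotimes_{z,\ i \geq 1} \Lambda(s_i(z)) \otimes \Gamma(\varphi_i(z)).
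\end{equation}
Here $z$ runs over the basis elements of positive even degree, and $s_i(z)$ and $\varphi_i(z)$ have weight $2p^i$ and degrees $p^i|z|+1$ and $p^i|z|+2$. Writing $s_0(z) = \Sigma z$, the differential is given by $\partial(\Sigma y) = \delta y$ for $y \in V'$ and
\[\partial s_i(z) = \gamma_{p^i}(\delta z), \qquad \partial \varphi_i(z) = \gamma_{p^{i-1}}(\delta z)^{p-1} s_{i-1}(z) - p\lambda_i s_i(z).\]
The factor $\Gamma(V[1] \oplus \Sigma V'[2])$ is an integral form of Knudsen's complex. If $M$ is a surface then $E(V,V')=0$, and the derived tensor product is the whole answer.

\subsection{Dependence on the cup product}

\begin{thm}\label{thm:invariance}
Fix an even dimension $d$, and let $\cO$ denote the orientation system.
\begin{enumerate}[(i)]
\item The groups $H_*(C_n(M);\bF_p)$ depend only on the cup product
\[H^*_c(M;\cO \otimes \bF_p)^{\otimes 2} \lra H^*_c(M;\bF_p).\]
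\item The groups $H_*(C_n(M);\bZ)$ depend only on the cup product
\[C^*_c(M;\cO)^{\otimes 2} \lra C^*_c(M;\bZ),\]
regarded as a morphism in the derived category of $\bZ$.
\item If $M$ is orientable with torsion-free homology, then the groups $H_*(C_n(M);\bZ)$ depend only on the ring $H^*_c(M;\bZ)$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (i) is immediate from Corollary \ref{cor:Main}. In (ii), the same $V$, $V'$ and $\delta$ serve for any two manifolds with isomorphic data, and a finitely generated abelian group is determined by its localisations. In (iii) the complexes are equivalent to their cohomology, which is free, so the morphism in (ii) is determined by its effect on cohomology.
\end{proof}

\begin{example}
The configuration spaces of $SU(3)$ and $S^3 \times S^5$ have isomorphic integral homology, as do those of $Sp(2)$ and $S^3 \times S^7$. These pairs of manifolds are distinguished by $Sq^2$ and by the mod 3 operation $P^1$ respectively.
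\end{example}

\begin{rem}
The hypothesis on torsion in (iii) cannot be dropped. For $p$ odd, let $N_1$ be the connected sum of three lens spaces $L(p,1)$, and let $N_2$ be $(p,p,p)$-surgery on the Borromean rings. Both have $H_1 = (\bZ/p)^3$, so their integral cohomology rings agree, but the triple cup product on $H^1(N_j;\bF_p)$ vanishes only for $j=1$. Let $M_j$ be $N_j \times S^1$ with a point removed. The rings $H^*_c(M_j;\bZ)$ agree, while $\delta$ has different ranks modulo $p$. So by Corollary \ref{cor:Main} the spaces $C_2(M_j)$ have different mod $p$ Betti numbers.
\end{rem}

\subsection{The torus}
Let $T = S^1 \times S^1$. For a field $R$ put $P_R = \sum_{n,i} \dim H_i(C_n(T);R)\, q^nt^i$, and let
\[Q = 1 + \frac{q(1+t)^2(1+q^3t^3)}{(1-q)(1-q^2t^2)^2}, \qquad \Pi_p = \prod_{i \geq 1}\frac{1+q^{2p^i}t^{2p^i-1}}{1-q^{2p^i}t^{2p^i-2}}.\]

\begin{thm}\label{thm:torus}
For every $p$ and $n$, the $p$-primary torsion of $H_*(C_n(T);\bZ)$ is annihilated by $p$. Furthermore $P_\bQ = Q$, and
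\[P_{\bF_p} = \begin{cases}
\dfrac{(1+qt^2)(1+q^2t)}{(1-q)(1-qt)^2}\cdot\Pi_2 & p=2,\\[2ex]
\Big(Q - \dfrac{q^6t^4(1+t)}{1-q^3}\Big)\cdot\Pi_3 & p=3,\\[2ex]
Q\cdot\Pi_p & p \geq 5.
\end{cases}\]
\end{thm}

This determines the integral homology, as the summands $\bZ/p$ are counted by $(P_{\bF_p} - Q)/(1+t)$. The rational and mod 2 Betti numbers were known \cite{DCK, BCT}.

For $p \geq 5$ the only $p$-torsion for $n \leq 2p$ is a single $\bZ/p$ in $H_{2p-2}(C_{2p}(T))$. Its existence was shown in \cite{IRtorus}, where its uniqueness was left open. The first 3-torsion occurs for $n=7$, and is $\bZ/3$, $(\bZ/3)^2$, $\bZ/3$ in degrees $4$, $5$, $6$. The formulas also give $H^5(C_6(T);\bZ) \cong \bZ^9 \oplus (\bZ/2)^8$, in agreement with Napolitano's calculation \cite{Napolitano}.

\begin{proof}
Take bases $u,a,b,v$ of $V$ and $u',a',b',v'$ of $V'$, in degrees $0,1,1,2$, with
\[\delta u' = u^2, \quad \delta a' = 2ua, \quad \delta b' = 2ub, \quad \delta v' = 2\omega, \qquad \text{where } \omega := ab+uv.\]
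In \eqref{eq:Tate} we may replace $\bk[u] \otimes \Lambda(\Sigma u')$ by $\bk[u]/(u^2)$. Then $\gamma_2(\omega) = uvab$, and $\gamma_j(\omega)=0$ for $j \geq 3$.

Put $\alpha = \Sigma a'$, $\beta = \Sigma b'$ and $s = \Sigma v'$, and let $\Omega^j = \Lambda^j(a,b) \otimes \Gamma(v,\alpha,\beta)$. Write $\partial_\alpha$ and so on for the derivations dual to the generators, and let $\nabla = a\partial_\alpha + b\partial_\beta$. As $\partial_\alpha\gamma_j(\alpha) = \gamma_{j-1}(\alpha)$, the sequence
\begin{equation}\label{eq:Poincare}
0 \lra \Gamma(v) \lra \Omega^0 \overset{\nabla}\lra \Omega^1 \overset{\nabla}\lra \Omega^2 \lra 0
\end{equation}
is split exact over $\Gamma(v)$. Let
\[K = \bk[u]/(u^2) \otimes \Lambda(s) \otimes \Omega^*, \qquad \partial_K = u\nabla + \omega\partial_s.\]
Our complex is obtained from $(K, 2\partial_K)$ by adjoining $s_i = s_i(v')$ and $\varphi_i = \varphi_i(v')$ for $i \geq 1$. We record an element of weight $n$ and degree $2n-i$ by $q^nt^i$.

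\emph{The homology of $(K,\partial_K)$ is free, with series $Q$.} Both $K/uK$ and $uK$ are isomorphic to $(\Lambda(s) \otimes \Omega^*, ab\,\partial_s)$, whose homology is $\Omega^0 \oplus \Omega^1 \oplus s\Omega^1 \oplus s\Omega^2$. The connecting map vanishes on $\Omega^1 \oplus s\Omega^2$, and on the rest it is
\[\Phi : \Omega^0 \oplus s\Omega^1 \lra \Omega^1 \oplus s\Omega^2, \qquad f + s\eta \longmapsto (\nabla f + v\eta) - s\nabla\eta.\]
Let $\Omega^0_+$ be spanned by the monomials involving $\alpha$ or $\beta$. By \eqref{eq:Poincare}, the kernel of $\Phi$ consists of the elements $f_0 - vh + s\nabla h$ with $f_0 \in \Gamma(v)$ and $h \in \Omega^0_+$, and $\eta + s\zeta \mapsto \nabla\eta + v\zeta$ identifies the cokernel with $\Omega^2$. So the homology is free. Let $\Theta = (1-q)^{-1}(1-q^2t^2)^{-2}$ be the series of $\Omega^0$. The contributions of $\ker\Phi$, of $\Omega^1 \oplus s\Omega^2$, of $u(\Omega^0 \oplus s\Omega^1)$ and of $u\cdot\mathrm{coker}\,\Phi$ add up to
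\[(1+q\Theta) + (2qt+q^4t^3)\Theta + (qt^2+2q^4t^4)\Theta + q^4t^5\Theta = Q.\]

Let $Z_i = \Lambda(s_i) \otimes \Gamma(\varphi_i)$ with $\partial\varphi_i = -p\lambda_is_i$. It is a sum of $\bk$ and Moore complexes, and $\bigotimes_{i \geq 1} Z_i$ has series $\Pi_p$.

\emph{The case $p \geq 5$.} Here $\omega^{p-1}$ and the $\gamma_{p^i}(\omega)$ with $i \geq 1$ vanish. So the complex is $(K,2\partial_K) \otimes \bigotimes_{i \geq 1} Z_i$, and the claims follow, including $P_\bQ=Q$.

\emph{The case $p=2$.} We have $\partial s_1 = 4uvab$, $\partial\varphi_1 = 2\omega s - 2s_1$ and $\partial\varphi_2 = 4uvab\,s_1 - 2\lambda_2s_2$. Replacing $s_1$ by $s_1 - \omega s$ and $\varphi_2$ by $\varphi_2 + 2uvab\,\varphi_1$ again identifies the complex with $(K,2\partial_K) \otimes \bigotimes_{i \geq 1} Z_i$. As $(K,\partial_K)$ has free homology, $(K,2\partial_K)$ is a sum of shifts of $\bk$ and of Moore complexes. So the torsion is killed by 2. Modulo 2 the differential vanishes, which gives the series.

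\emph{The case $p=3$.} The complex is $Y \otimes \bigotimes_{i \geq 2} Z_i$, where $Y = K \otimes \Lambda(s_1) \otimes \Gamma(\varphi)$ with $\varphi = \varphi_1$ has differential
\[\partial = 2\partial_K + (8uvab\,s - 6s_1)\partial_\varphi.\]
For $c \in K$ put $J(s_1\gamma_j(\varphi)c) = \gamma_{j+1}(\varphi)c$ and $J(\gamma_j(\varphi)c)=0$. The chain map $6 + \partial J + J\partial$ sends $c$ to $6c$, sends $s_1c$ to $8uvab\,sc$, and kills the terms with $j \geq 1$. So multiplication by 6 on $H_*(Y)$ factors through the torsion-free group $H_*(K)$, and the torsion is killed by 3.

Modulo 3 the factor $\Lambda(s_1)$ splits off. For the remaining factor we repeat the first calculation with $\Gamma(\varphi)$ tensored on. The only change is that $\Phi(f+s\eta)$ acquires the term $\epsilon\,s\,vab\,\partial_\varphi f$, for a unit $\epsilon$. Choose a section $\kappa : \Omega^2 \to \Omega^1$ of $\nabla$ commuting with $v$ and $\partial_\varphi$. Then $f+s\eta$ is in the kernel precisely when
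\[\eta = \nabla h + \epsilon\kappa(vab\,\partial_\varphi f) \qquad\text{and}\qquad \nabla(f+vh) + \epsilon\kappa(v^2ab\,\partial_\varphi f) = 0\]
for some, necessarily unique, $h \in \Omega^0_+ \otimes \Gamma(\varphi)$. Applying $\nabla$ shows that the second equation is equivalent to $v^2\partial_\varphi f=0$ together with $f = f_0 - vh$ for some $f_0 \in \Gamma(v,\varphi)$. As $v^3=0$, the kernel is parametrised as before, with the one extra condition $v^2\partial_\varphi f_0=0$.

Now $v^2\gamma_j(v) = (j+1)(j+2)\gamma_{j+2}(v)$ is nonzero exactly when $3 \mid j$. So the series of the kernel drops by $q^6t^4/((1-q^3)(1-q^6t^4))$, and that of the cokernel drops by $t$ times this. This gives the stated formula.
\end{proof}

\section{Proof of Theorems \ref{thm:NoLabels} and \ref{thm:Main}}

For simplicial modules, $\Sym$ and $\Lambda^n$ are applied degreewise, and $N$ denotes normalised chains. We write $B(X,Y,\bk)$ for the normalised two-sided bar construction of a map $Y \to X$ of commutative dga's, with its shuffle product, and $B(Y) = B(\bk,Y,\bk)$. All algebras are $\bk$ in weight 0 and are torsion-free over $\bk$, apart from their reductions modulo $p$. In particular bar constructions preserve quasi-isomorphisms.

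Let $\cV$ and $\cV'$ be the simplicial modules of singular chains of $(\oM,\partial\oM)$ with coefficients in $\cO \otimes \bk$ and in $\bk$. From now on $\cV$ and $V$ have weight 1, and $\cV'$ and $V'$ have weight 2. Each singular simplex not in the boundary gives a basis element $x'$ of $\cV'$, and a basis element $x$ of $\cV$ defined up to sign. The diagonal $x' \mapsto x \otimes x$ induces a map $\Sym(\cV') \to \Sym(\cV)$, and we set
\[\cC := \Sym(\cV) \otimes_{\Sym(\cV')} \bk.\]
In each simplicial degree $\Sym(\cV)$ is a free $\Sym(\cV')$-module on the square-free monomials, and these form a basis of $\cC$.

\begin{lem}\label{lem:presentation}
The group $\widetilde{H}_{*+rn}(C_n(M;L)^+;\bk)$ is isomorphic to $\pi_*\cC(n)$ if $r$ is even, and to $\pi_*\Lambda^n\cV$ if $r$ is odd. For $L=0$ the isomorphism is induced by a map of simplicial commutative algebras $\cC \to \widetilde{\bk}[\mathrm{Sing}\,\gC(M)]$.
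\end{lem}
\begin{proof}
For a pair $(X,X_0)$, let $Y_n \subset X^n$ consist of the tuples having a repeated entry or an entry in $X_0$. The group $\fS_n$ acts freely on the complement of $Y_n$, and the functor $(X,X_0) \mapsto (X^n,Y_n)$ takes homotopies to equivariant homotopies.

Take $(X,X_0) = (\oM,\partial\oM)$. This is a retract of a finite simplicial pair, so $(X^n,Y_n)$ is an equivariant retract of a finite $\fS_n$-CW pair (cf.\ \cite[Lemma 3.1]{RW}). Hence
\begin{equation}\label{eq:BM}
C_*(X^n,Y_n;\cO^{\boxtimes n} \otimes \bk) \otimes_{\fS_n} \mathrm{sgn}^{\otimes r}
\end{equation}
calculates the Borel--Moore homology of $C_n(M)$ with coefficients in the orientation system of the rank $rn$ vector bundle $C_n(M;L)$. By the Thom isomorphism this is $\widetilde{H}_{*+rn}(C_n(M;L)^+;\bk)$.

By homotopy invariance we may replace $(X,X_0)$ in \eqref{eq:BM} by the realisation of its singular complex, and then use simplicial chains. This gives the quotient of $\cV^{\otimes n}$ by the tuples with a repeated simplex, tensored over $\fS_n$ with $\mathrm{sgn}^{\otimes r}$. That is $\cC(n)$ for even $r$ and $\Lambda^n\cV$ for odd $r$. For $L=0$ the comparison sends a set of $n$ singular simplices of $\oM$ to the singular simplex of $C_n(M)^+$ which they define, and this is multiplicative.
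\end{proof}

Say that a torsion-free graded-commutative dga $A$ \emph{has divided powers} if $x^j \in j!A$ for all $j$ and all $x$ of positive even degree. The algebras $\Gamma(U)$ have divided powers. If $A$ does, then each chain map $U \to A$ extends uniquely to a map of dga's $\Gamma(U) \to A$.

\begin{lem}\label{lem:dp}
If $\cA$ is a torsion-free simplicial commutative algebra then $N\cA$ has divided powers. They are given by a formula which is defined, and natural, for all simplicial commutative rings. If $A$ is a torsion-free commutative dga then $B(A)$ has divided powers.
\end{lem}
\begin{proof}
For $x \in N_m\cA$ the power $x^j$ is a signed sum over $(m,\ldots,m)$-shuffles. If $m$ is positive and even then $\fS_j$ acts freely on these by permuting the blocks, and preserves the summands. The sum over orbit representatives is $\gamma_j(x)$. The same argument applies to an element $[a_1|\cdots|a_l] \in B(A)$ of positive even degree. The multinomial theorem extends it to sums of such elements.
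\end{proof}

\begin{lem}\label{lem:bar}
If $U$ is a minimal complex in positive weights, then there is a quasi-isomorphism of dga's $\Gamma(\Sigma U \oplus D(U)) \to B(\Gamma(U))$ sending $\Sigma x$ to $[x]$.
\end{lem}
\begin{proof}
Choose a basis of $U$. The algebra $\Gamma(U)/p$ has zero differential, and is a tensor product of algebras of three kinds:
\begin{itemize}
\item $\bF_p[x]$ with $|x|=0$;
\item $\Lambda(x)$ with $|x|$ odd;
\item $\bF_p[c]/(c^p)$ with $c = \gamma_{p^i}(e)$, where $i \geq 0$ and $|e|$ is positive and even.
\end{itemize}
The homologies of their bar constructions are well known \cite{Cartan, Tate}. As algebras with divided powers they are respectively $\Lambda([x])$, $\Gamma([x])$ and $\Lambda([c]) \otimes \Gamma([c^{p-1}|c])$. So $H_*(B(\Gamma(U))/p)$ is the free divided power algebra on the classes $[x]$, for all basis elements $x$, together with
\[[\gamma_{p^i}(e)] \quad\text{and}\quad \varphi_{i,e} := [\gamma_{p^{i-1}}(e)^{p-1} \,|\, \gamma_{p^{i-1}}(e)] \qquad (i \geq 1).\]
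It is graded by bar length.

Regard $\varphi_{i,e}$ as an element of $B(\Gamma(U))$. By \eqref{eq:lambda} and minimality its boundary is divisible by $p$, and
\[\tfrac{1}{p}\partial\varphi_{i,e} = \pm\lambda_i[\gamma_{p^i}(e)] + (\text{terms of bar length } 2).\]
Send the two generators of the corresponding Moore complex in $D(U)$ to $\varphi_{i,e}$ and $\frac1p\partial\varphi_{i,e}$. By Lemma \ref{lem:dp} this defines a map of dga's. On mod $p$ homology it sends the monomial basis to the monomial basis, up to units and terms of greater bar length, so it is an isomorphism. Both sides are free of finite rank in each weight, so the map is a quasi-isomorphism.
\end{proof}

For a simplicial module $\cU$ write $\Sigma\cU = \widetilde{\bk}[S^1] \otimes \cU$.

\begin{lem}\label{lem:Cartan}
Let $\cU$ be a degreewise free simplicial $\bk$-module concentrated in one positive weight, and let $\iota : U \to N\cU$ be a quasi-isomorphism from a minimal complex. Then $\iota$ extends to a quasi-isomorphism of dga's $\Gamma(U \oplus E(U)) \to N\Sym(\cU)$.
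\end{lem}
\begin{proof}
By minimality $\iota$ is a split injection. So any two choices of $(\cU,\iota)$ are related by a chain homotopy equivalence under $U$, and hence, by the Dold--Kan correspondence, by a simplicial homotopy equivalence. The functor $\Sym$ preserves these, so the claim depends only on $U$. By the Eilenberg--Zilber theorem it is closed under direct sums.

It is also closed under suspension. The algebra $\Sym(\Sigma\cU)$ is the diagonal of the simplicial bar construction on $\Sym(\cU)$. So Lemma \ref{lem:bar}, the claim for $U$, and the shuffle map give quasi-isomorphisms
\begin{equation}\label{eq:susp}
\Gamma(\Sigma U \oplus E(\Sigma U)) \lra B(\Gamma(U \oplus E(U))) \lra B(N\Sym(\cU)) \lra N\Sym(\Sigma\cU).
\end{equation}
Here we used that $E(\Sigma U) = \Sigma E(U) \oplus D(U \oplus E(U))$.

Every minimal complex is a sum of suspensions of $\bk$ and of complexes $\bk \overset{p^l}\to \bk$ in degrees $(1,0)$. For these $E(U)=0$. The claim is trivial for $\bk$, and so holds for $\Sigma\bk$. For $\bk \overset{p^l}\to \bk$, take $\cU$ to correspond to $U$ under Dold--Kan. Modulo $p$ the map $\Gamma(U) \to N\Sym(\cU)$ agrees with that for $\bk \oplus \Sigma\bk$. Both sides are finitely generated in each bidegree, so it is a quasi-isomorphism.
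\end{proof}

We next show that the classes coming from $E(U)$, regarded as operations, vanish on products. Suppose for now that $p$ is odd. Put $\bS^m = \widetilde{\bF}_p[S^1]^{\otimes m}$, in weight 1. By Lemma \ref{lem:Cartan},
\[A_m := \pi_*\Sym(\bS^m) \cong \big(\Gamma(\Sigma^m\bk[1]) \otimes \Gamma(E_m)\big)/p.\]
A basis element of $E_m$ of weight $n$ has degree $<mn$. This follows by induction on $m$, since $p^imn+2 < (m+1)p^in$ for $i \geq 1$. Thus $A_m = \Gamma(\Sigma^m\bk[1])/p \oplus I_m$, where $I_m$ is spanned by the classes of weight $n$ and degree $<mn$, for all $n$. It is concentrated in weights $\geq 2$, and $I_0=0$.

If $\cB$ is a simplicial commutative $\bF_p$-algebra, a class $z \in \pi_m\cB$ is represented by a linear map $\bS^m \to \cB$, unique up to homotopy. It therefore induces a ring map $z_* : A_m \to \pi_*\cB$.

\begin{lem}\label{lem:vanishing}
Let $p$ be odd. Suppose $z \in \pi_m\cB$ is a sum of products $xy$, in each of which either $x$ and $y$ have positive degree, or $x$ has degree $0$ and $x^2=0$. Then $z_*(I_m)=0$.
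\end{lem}
\begin{proof}
The diagonal $\bS^m \to \bS^m \oplus \bS^m$ induces a coproduct $\psi$ on $A_m$, and
\begin{equation}\label{eq:sum}
(z_1+z_2)_* = \mathrm{mult} \circ (z_{1*} \otimes z_{2*}) \circ \psi.
\end{equation}
As $\psi$ preserves weight and degree, $\psi(I_m) \subset I_m \otimes A_m + A_m \otimes I_m$. So it suffices to treat a single product $z=xy$, with $|x|=a$ and $|y|=b$. Then $z_* = \mathrm{mult} \circ (x_* \otimes y_*) \circ \mu_{a,b}$, where $\mu_{a,b} : A_m \to A_a \otimes A_b$ is induced by the natural maps
\[\Sym^n(\bS^a \otimes \bS^b) \lra \Sym^n(\bS^a) \otimes \Sym^n(\bS^b).\]
If $a=0$ and $x^2=0$ then $x_*$ vanishes in weights $\geq 2$, and we are done. It remains to prove that $\mu_{a,b}(I_m)=0$ when $a,b \geq 1$.

For $n \geq 1$ there are maps $\bS^1 \otimes \Sym^n(\bS^b) \to \Sym^n(\bS^1 \otimes \bS^b)$ given by $e \otimes w_1\cdots w_n \mapsto (e \otimes w_1)\cdots(e \otimes w_n)$, for $e$ a simplex of $S^1$. They induce a suspension map $\sigma : A_b \to A_{b+1}$ in positive weights. Under the identification $A_{b+1} \cong H_*(B(A_b))$ from \eqref{eq:susp}, it sends $w$ to $\pm[w]$. So its kernel consists of the decomposables of the algebra $A_b$.

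For $b \geq 1$, $A_b$ is a connected commutative Hopf algebra in which the $p$th power of each element of positive degree vanishes. In such a Hopf algebra no nonzero primitive is decomposable \cite[Proposition 4.20]{MM}. Hence $\sigma$ is injective on the primitives of $A_b$.

We now induct on $a$, with $m=a+b$ fixed. For $a=1$ the claim holds because $A_1$ vanishes in weights $\geq 2$. Let $a \geq 2$ and let $\theta \in I_m$ have weight $n$. By a second induction, suppose that $\mu_{a,b}$ kills $I_m$ in weights $<n$.

Each term of $\psi(\theta) - \theta \otimes 1 - 1 \otimes \theta$ has a factor in $I_m$ of weight $<n$. Apply \eqref{eq:sum} to $x(y_1+y_2) = xy_1+xy_2$ in the universal example $\Sym(\bS^a \oplus \bS^b \oplus \bS^b)$. We obtain
\[(1 \otimes \psi)\mu_{a,b}(\theta) = (xy_1)_*\theta + (xy_2)_*\theta,\]
which says that $\mu_{a,b}(\theta) \in A_a \otimes \mathrm{Prim}(A_b)$. On the other hand
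\[(1 \otimes \sigma)\mu_{a,b}(\theta) = \pm\mu_{a,b+1}(\sigma\theta) = \pm(\sigma \otimes 1)\mu_{a-1,b+1}(\theta) = 0.\]
The first two equalities come from inserting the new factor $\bS^1$ into $\bS^b$ or into $\bS^{a-1}$. They use that a permutation of the factors of $\bS^{m+1}$ is homotopic to $\pm\mathrm{id}$, and so acts on $\pi_*\Sym^n$ by a sign. The last equality is the induction on $a$. As $\sigma$ is injective on primitives, $\mu_{a,b}(\theta)=0$.
\end{proof}

Let $p$ be arbitrary again. To apply this lemma we must arrange that classes of degree zero square to zero. We define simplicial algebras $f : \cA = \Sym(\cU) \to \cB$, a minimal model $\iota : U \to N\cU$, and a quotient $G$ of $\Gamma(V)$, in two cases.

If $V_0=0$, take $\cU = \cV'$, $U=V'$, $\cB = \Sym(\cV)$ and $G = \Gamma(V)$.

If $V_0 \neq 0$ then $M$ is closed, and $V_0$ and $V'_0$ have rank one. Change the equivalences $V \to N\cV$ and $V' \to N\cV'$ by chain homotopies so that generators $u \in V_0$ and $u' \in V'_0$ map to the elements $x_0$ and $x_0'$ given by a point of $M$. Then $\delta u'$ is a unit multiple of $u^2$. As $H_0(V') = \bk$, there is a splitting of complexes $V' = \bk u' \oplus U$. Take
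\[\cU = \cV'/\bk x_0', \qquad \cB = \Sym(\cV)/(x_0^2), \qquad G = \Gamma(V)/(u^2).\]

In both cases $E(U) = E(V')$, the elements of $V_0$ square to zero in $G$, and the following hold.
\begin{enumerate}[(a)]
\item $\cB$ is degreewise free over $\cA$, and $\cB \otimes_\cA \bk = \cC$.
\item There is a quasi-isomorphism $k : G \otimes \Gamma(E(V)) \to N\cB$. This is Lemma \ref{lem:Cartan}, together with the fact that $u^2$ and $x_0^2$ are not zero-divisors in the second case.
\item The map $f \circ \iota : U \to N\cB$ is chain homotopic to $k \circ \delta$. This is because $\cV' \to \Sym^2(\cV)$ factors through $\cV \otimes \cV$, and the shuffle map $N\cV \otimes N\cV \to N(\cV \otimes \cV)$ is an equivalence which induces the product.
\item The map $B(\Gamma(V),\Gamma(V'),\bk) \to B(G,\Gamma(U),\bk)$ is a quasi-isomorphism. In the second case this holds because $\Gamma(V)$ is free over $\bk[u']$ with quotient $G$.
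\end{enumerate}

\begin{lem}\label{lem:null}
The quasi-isomorphism $j : \Gamma(U \oplus E(U)) \to N\cA$ of Lemma \ref{lem:Cartan} may be chosen so that the restriction of $f \circ j$ to $E(U)$ is chain nullhomotopic.
\end{lem}
\begin{proof}
We first claim that each class in $\pi_*(\cA/p)$ has the same image in $\pi_*(\cB/p)$ as a class from $\Gamma(U)/p$ of the same bidegree. Choose a basis $z_1,\ldots,z_l$ of $U/p$, with $|z_i|=m_i$. It gives an isomorphism $\bigotimes_i \pi_*\Sym(\bS^{m_i}) \cong \pi_*(\cA/p)$. By naturality of divided powers, this takes the tensor product of the subalgebras $\Gamma(\Sigma^{m_i}\bk)/p$ onto the image of $\Gamma(U)/p$. Factors with $m_i=0$ are equal to these subalgebras. For $m_i>0$, (c) shows that $f_*$ is given on the $i$th factor by $(k\delta z_i)_*$.

If $p$ is odd then $k\delta z_i$ is a sum of products as in Lemma \ref{lem:vanishing}. So $f_*$ kills each $I_{m_i}$, and the claim follows.

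If $p=2$ then the diagonal of $z_i$ is a symmetric tensor in $(V/2)^{\otimes 2}$, by commutativity of the cup product. It is thus a sum of terms $x \otimes y + y \otimes x$ and $x \otimes x$, the latter with $|x|>0$. Both kinds multiply to zero in $\Gamma(V)/2$, so $\delta z_i=0$. Hence $f_*$ kills the $i$th factor in positive weights, and the claim follows again.

Now start with any choice of $j$. Let $g$ and $g'$ generate one of the Moore complexes in $E(U)$, with $\partial g = pg'$. Then $j(g)$ is a cycle modulo $p$. By the claim there is a $c \in \Gamma(U)$ of the same bidegree such that $fj(g-c)$ is a boundary modulo $p$. As $U$ is minimal, $\partial c$ is divisible by $p$. Making such a choice for each Moore complex, the substitutions
\[g \longmapsto g-c, \qquad g' \longmapsto g' - \tfrac1p\partial c\]
define an automorphism of $\Gamma(U \oplus E(U))$ fixing $U$. After precomposing $j$ with it we have $fj(g) = \partial h + ph'$ for some $h,h' \in N\cB$. As $N\cB$ is torsion-free, $fj(g') = \partial h'$. Then $g \mapsto h$, $g' \mapsto h'$ is a nullhomotopy.
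\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:NoLabels} and \ref{thm:Main}]
Suppose that $r$ is odd. Quillen's d\'ecalage isomorphism \cite[I.4.3.2.1]{Illusie} states that $\pi_*\Lambda^n\cV \cong \pi_{*+n}\Sym^n(\Sigma\cV)$ for degreewise flat $\cV$. The result follows from Lemmas \ref{lem:presentation} and \ref{lem:Cartan}, as complexes of free $\bk$-modules with isomorphic homology are equivalent.

Suppose that $r$ is even. Choose $j$ as in Lemma \ref{lem:null}, and put $S = \Gamma(U \oplus E(U))$. By (a) and the Eilenberg--Zilber theorem there are quasi-isomorphisms of commutative dga's
\[B(N\cB, S, \bk) \lra B(N\cB, N\cA, \bk) \lra N\cC,\]
where $S$ acts on $N\cB$ through $f_0 := f \circ j$.

Let $f_1 : S \to N\cB$ be the map of dga's given by $k \circ \delta$ on $U$ and by zero on $E(U)$. By (c) and Lemma \ref{lem:null}, $f_0$ and $f_1$ are chain homotopic on $U \oplus E(U)$. By the Dold--Kan correspondence these two restrictions lift jointly to a chain map $U \oplus E(U) \to N(\cB^{\Delta^1})$.

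The path object $\cB^{\Delta^1}$ is a torsion-free simplicial commutative algebra. So by Lemma \ref{lem:dp} the lift extends to a map of dga's $S \to N(\cB^{\Delta^1})$. By uniqueness of extensions, its composites with the two evaluation maps are $f_0$ and $f_1$. The evaluation maps are quasi-isomorphisms, so $B(N(\cB^{\Delta^1}),S,\bk)$ maps quasi-isomorphically to the bar constructions formed with $f_0$ and with $f_1$. We may therefore use $f_1$.

This map factors as
\[S = \Gamma(U) \otimes \Gamma(E(V')) \xrightarrow{\ \delta \otimes \text{augmentation}\ } G \subset G \otimes \Gamma(E(V)) \overset{k}\lra N\cB.\]
So by (b) and the shuffle map we have
\[N\cC \simeq B(G,\Gamma(U),\bk) \otimes \Gamma(E(V)) \otimes B(\Gamma(E(V')))\]
as commutative dga's. By (d) the first factor is $\Gamma(V) \otimes^\bL_{\Gamma(V')} \bk$. By Lemma \ref{lem:bar} the last is equivalent to $\Gamma(\Sigma E(V') \oplus D(E(V')))$. Both theorems now follow from Lemma \ref{lem:presentation}.
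\end{proof}

\begin{rem}
These equivalences involve choices, and cannot be natural in $M$: a homeomorphism acting trivially on $H_*(M)$ can act nontrivially on $H_*(C_n(M))$, see \cite[Section 2.4]{RW}. The product which they respect is superposition. We make no claim about the cup product on $H^*(C_n(M))$.
\end{rem}

\end{document}
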